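\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ii}{\mathrm i}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Osc}{Osc}

\begin{document}

\title[KPZ fixed point for long range zero-range processes]{The KPZ fixed point limit of strongly asymmetric long range zero-range processes}
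\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary zero-range processes on $\Z$ whose jump probability has a symmetric part of order $|x|^{-(1+\alpha)}$ and a fixed nearest-neighbor asymmetry. Sethuraman showed that their fluctuations follow a fractional stochastic heat equation when $\alpha<3/2$, and a fractional stochastic Burgers equation when $\alpha=3/2$. For larger $\alpha$, KPZ behavior was predicted.

We prove this prediction for $3/2<\alpha<2$. At every density where the flux has nonzero curvature, the height function converges in the $1:2:3$ scale, jointly at finitely many space-time points, to the stationary KPZ fixed point. In particular, the current along the characteristic has Baik-Rains fluctuations. The only conditions on the rate $g$ are that $g(k)$ and $k/g(k)$ be Lipschitz. The process need not be attractive or solvable, and no spectral gap is assumed.
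\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to identify the equilibrium scaling limit of long range zero-range processes whose asymmetry does not vanish with the scaling parameter. Three lines of work lead to this question and to our method. We describe them in turn, and then outline the results.

\subsection{The long range KPZ class}
Consider a conservative particle system on $\Z$ with a drift, and with jumps of length $|x|$ at rate of order $|x|^{-(1+\alpha)}$. From bounds on occupation times of exclusion processes, Bernardin, Gon\c calves and Sethuraman \cite{BGS} conjectured that the KPZ exponents hold for $\alpha\ge3/2$.

Sethuraman \cite{S} found the same threshold in the density fluctuations of zero-range processes; see \cite{GJ} for exclusion. For $\alpha<3/2$ the limit is Gaussian. For $\alpha=3/2$ the limit points solve a fractional stochastic Burgers equation. For $3/2<\alpha<2$ he derived a fractional Burgers equation, whose solutions were later shown to be unique \cite{GP2}, but only for an asymmetry tending to zero at a specific rate. He took this as evidence that the process with fixed asymmetry belongs to the standard KPZ class.

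\subsection{The KPZ fixed point}
The conjectured scaling limit of that class is the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR}. Convergence to it is known for solvable models, such as TASEP \cite{MQR}, ASEP and the stochastic six-vertex model \cite{ACH}, and the KPZ equation \cite{V,Wu}. Preliminary preprints of Armstrong, and of Bou-Rabee, Yang and Zhang, announce the corresponding limit for some first and last passage percolation models; see the introduction of \cite{X}. For a class of totally asymmetric zero-range processes with concave increasing rates, the KPZ exponents were obtained in \cite{BKS}.

All of these models obey a comparison principle. A zero-range process with a non-monotone rate is not attractive, and its flux need not be convex or concave.

\subsection{Comparison of viscosities}
Quastel and Sarkar \cite{QS} proposed to compare two dynamics with a common invariant measure by Duhamel's formula; see \cite{GGP} concerning the scope of their results. The error is a pairing of a forward gradient with a backward gradient. Energy estimates show only that it is bounded.

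The work closest to ours is that of Gr\"afner, Gubinelli and Perkowski \cite{GGP}, which builds on drafts cited there. They compare stochastic Burgers equations with different viscosities, and show that the pairing is small by the Cole-Hopf formula and a correlation inequality on Wiener space. We also compare viscosities through a negative correlation, but we have no Cole-Hopf formula, and the gradients of our process have no sign.

\subsection{Sketch of main results}
Theorem \ref{main} states that for $3/2<\alpha<2$ the strongly asymmetric process of \cite{S} converges to the stationary KPZ fixed point. The proof has three parts.

First, we treat zero-range processes whose rate is increasing, and either concave or convex. Their response to one extra jump is positive for any jump law. This reflects the monotonicity of jump counts in abelian particle models \cite{DF}. A Bochner identity, of the kind used for spectral gaps in \cite{BCDP}, then bounds the pairing of forward and backward responses (Proposition \ref{bochner}). Hence we may add viscosity until the limit is the KPZ equation.

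Second, for a general rate we cut the lattice into blocks of length $K$ slightly larger than $\log n$, where $n$ is the spatial scale. All block densities stay close to $\rho$. If each block equilibrated instantly, the block masses would form a process of the first kind. We join this idealized process to the true one by generators $L_w$, $0\le w\le 1$, treating blocks as quasi-reversible queues in the sense of \cite{K}. For $w\le K^{-20}$ the response is still positive. A Slepian type comparison then shows that such $w$ change the fluctuations by $O(Kn^{-1/2})$.

Third, $L_w$ is dissipative for complex $w$ in a sector whose vertex lies at a distance of about $K^{1-\alpha}$ beyond $w=1$. Since $\alpha<2$, we can arrange that $K^{\alpha-1}$ is much smaller than $\log n$. The two-constants theorem then carries the estimate from small $w$ to $w=1$.

Section \ref{models} contains the model and the statements, and Section \ref{proofs} the proofs.

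\section{Models and Results}\label{models}

\subsection{Notation and Assumptions}
Let $3/2<\alpha<2$. Define $p(0)=0$ and
\[
p(x)=\frac{c_\alpha}{|x|^{1+\alpha}}+\beta\big(1_{\{x=1\}}-1_{\{x=-1\}}\big),\qquad x\neq0,
\]
where $c_\alpha$ makes $p$ a probability and $0<\beta\le c_\alpha$ is fixed. Let $g(0)=0$ and $g(k)>0$ for $k\ge1$. In the zero-range process $\eta_t$, a particle moves from $x$ to $y$ at rate $g(\eta_t(x))p(y-x)$. We assume
\begin{itemize}
\item[(LIP)] $k\mapsto g(k)$ is Lipschitz;
\item[(REG)] $k\mapsto k/g(k)$ is Lipschitz on $\{1,2,\dots\}$.
\end{itemize}
Condition (REG) gives $\inf_{k\ge1}g(k)>0$ and $|1/g(k+1)-1/g(k)|\le C/k$. It holds for every Lipschitz rate with $g(k)\ge c\sqrt k$, however it oscillates. It also holds for $g(k)=k^a$ with $0\le a\le1$, and for the decreasing rates $g(k)=1+a/k$ with $a>0$. This covers all the examples listed in \cite{S}.

For $0<\vartheta<\liminf_kg(k)$, the product measure with marginal proportional to $\vartheta^k/(g(1)\cdots g(k))$ is invariant \cite{A}. We index it by its density $\rho\in(0,\rho_*)$ and call it $\nu_\rho$. Then $\vartheta=\tilde g(\rho):=E_{\nu_\rho}[g(\eta(0))]$, and $\eta(0)$ has variance $\sigma^2=\tilde g(\rho)/\tilde g'(\rho)$. The flux is $j(\rho)=2\beta\tilde g(\rho)$. The process always starts from $\nu_\rho$.

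\subsection{Results}
Let $J_t$ be the net number of jumps from $(-\infty,0]$ to $[1,\infty)$ up to time $t$. The height function and its rescaling along the characteristic are
\begin{gather*}
h_t(x)=J_t-\sum_{0<y\le x}\eta_t(y)+\sum_{x<y\le0}\eta_t(y),\\
h^n_t(x)=n^{-1/2}(h-Eh)_{tn^{3/2}}\big(\lfloor xn+j'(\rho)tn^{3/2}\rfloor\big).
\end{gather*}
Let $\fh_t(x)$ be the KPZ fixed point started from a two-sided Brownian motion $\fh_0$ with $E[\fh_0(x)^2]=2|x|$. In terms of an independent directed landscape $\mathcal L$ \cite{DOV}, it is $\fh_t(x)=\sup_y\{\fh_0(y)+\mathcal L(y,0;x,t)\}$.

\begin{theorem}\label{main}
Let $3/2<\alpha<2$ and assume (LIP) and (REG). Let $\rho\in(0,\rho_*)$ satisfy $j''=j''(\rho)\neq0$. Then, as $n\uparrow\infty$,
\[
h^n_t(x)\ \Longrightarrow\ \operatorname{sgn}(j'')\,\frac{\sigma}{\sqrt2}\ \fh_{\sqrt2\sigma|j''|t}(x)
\]
in the sense of finite dimensional distributions in $(t,x)\in[0,\infty)\times\R$.
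\end{theorem}

The variable $\fh_1(0)$ has the Baik-Rains distribution $F_0$ \cite{BR,CFS}, so we obtain the following.

\begin{corollary}
Under the same hypotheses, as $t\uparrow\infty$,
\[
\operatorname{sgn}(j'')\,\frac{h_t(\lfloor j'(\rho)t\rfloor)-\big(j(\rho)-\rho j'(\rho)\big)t}{(\sigma^4|j''|t/2)^{1/3}}\ \Longrightarrow\ F_0 .
\]
\end{corollary}

\begin{remark}
The function $\tilde g$ is analytic. Unless $g$ is linear, in which case the particles are independent, the curvature condition excludes only isolated densities. The proof also gives the finite dimensional convergence of the density fluctuation field of \cite{S}, which in this scale is $-\nabla h^n_t$.
\end{remark}

\begin{remark}
Our analytic continuation needs $\alpha<2$. We do not prove the theorem for $\alpha\geq 2$ or for finite range jumps. Nor do we treat non-stationary initial data, or tightness in a path space.
\end{remark}

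\section{Proofs}\label{proofs}

Subsections \ref{ring} and \ref{blocks} replace the process by a network of blocks on a ring. Subsection \ref{canonical} gives static estimates for one block, and Subsection \ref{lumped} treats the idealized process of block masses. The family $L_w$ is defined in Subsection \ref{interp}, and is studied for small $w$ in Subsection \ref{cone}. We pass to $w=1$ in Subsection \ref{continuation} and identify the limit in Subsection \ref{identification}.

We divide all rates by $2\beta$. Then $j=\tilde g$ and $p=\delta_1+s$, where $s\ge0$ is symmetric and is a multiple of $|x|^{-1-\alpha}$ for $|x|\ge2$. Write $\theta=\tilde g(\rho)$. Fix $\epsilon>0$ with
\begin{equation}\label{eps}
(1+\epsilon)(1+2\epsilon)(\alpha-1+2\epsilon)<1 .
\end{equation}
Constants $c,C>0$ do not depend on $n$, and $n$ is large.

\subsection{Reduction to a ring}\label{ring}
Fix $0=t_0<\dots<t_d$ and $\varphi_0,\dots,\varphi_d\in C_c^\infty(\R)$ with $\sum_l\int\varphi_l=0$. Put $\tau_l=t_ln^{3/2}$. At a fixed time the height is a random walk, and $h^n_0(0)=0$. It is therefore enough to identify the limit of
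\begin{equation}\label{charf}
E\exp\Big\{\ii\sum_l\int\varphi_l(x)h^n_{t_l}(x)\,dx\Big\}.
\end{equation}

On a ring of even length $N$ we record the configuration $\eta$ and a winding number $W\in\Z$. If $x=x'+kN$ with $x'\in(-N/2,N/2]$, we set
\[
T_xF(\eta,W)=F(\eta+\delta_{x'},W+k).
\]
Thus $T_x$ adds a particle at $x\in\Z$. A jump from $x$ to $y$ removes a particle at $x$ and adds one at $y$, in this sense. Another choice of period only changes the coordinate $W$. In sums over sites the first index runs over a period, and any further index runs over $\Z$.

A \emph{profile} is a function $H$ on $\Z$ for which $H(x+N)-H(x)$ is a constant $c_H$. Its linear statistic is $\<H\>=\sum_xH(x)\eta(x)+c_HW$, so that $T_x\<H\>=\<H\>+H(x)$. Let $H_l$ be the profile with $c_{H_l}=\int\varphi_l$ and
\[
H_l(y)=\int_{-\infty}^{(y-\tilde g'(\rho)\tau_l)/n}\varphi_l,\qquad -N/2<y\le N/2 .
\]
Let $f_l=\exp\{\ii n^{-1/2}(\<H_l\>-e_l)\}$, where $e_l$ is the stationary mean of $\<H_l\>$ at time $\tau_l$ when $W$ starts at $0$. For a generator $L$, the analogue of \eqref{charf} is the stationary expectation
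\[
\Xi(L)=E\big[f_0\,e^{\tau_1L}f_1\,e^{(\tau_2-\tau_1)L}f_2\cdots f_d\big].
\]

Every dynamics below conserves the number of particles. The states with a given number form a \emph{sector}, which is finite apart from $W$. So semigroup identities can be checked one sector at a time.

We say that $F$ has \emph{twist} $\lambda$ if $e^{-\ii\lambda W}F$ does not depend on $W$. Let $L$ and $L'$ have the same invariant measure. Let $F_u$ be the expectation under $L'$ of $\prod_{\tau_l>u}f_l$ given the state at time $u$. Define $\hat F_u$ in the same way from $\prod_{\tau_l<u}f_l$, running the adjoint $L^*$ backwards from time $u$. These functions are bounded by $1$ and have opposite twists. Duhamel's formula reads
\begin{equation}\label{duhamel}
\Xi(L)-\Xi(L')=\int_0^{\tau_d}E\big[\hat F_u\,(L-L')F_u\big]\,du .
\end{equation}

Suppose $L'$ is a zero-range generator whose jump matrix $Q$ has zero row and column sums. Then
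\begin{equation}\label{energy}
\begin{gathered}
E[\hat F\,L'F]=\theta\sum_{x,y}Q(x,y)E[T_x\hat F\,T_yF],\\
\theta\int_0^{\tau_d}\sum_{x,y}Q(x,y)E|T_xF_u-T_yF_u|^2du\le1 .
\end{gathered}
\end{equation}
The second line follows from the first by differentiating $E|F_u|^2$. The same bound holds for $\hat F_u$, with the jump matrix of $L$.

\begin{lemma}\label{lem:ring}
Let $N\in[n^{11},2n^{11})$ be a power of two, and let $L$ be the generator on the ring of length $N$. Then $\Xi(L)$ differs from \eqref{charf} by $o(1)$.
\end{lemma}

\begin{proof}
Let $\tau=n^{3/2}$ and $R=\tau^5$. On a ring of even length $N'\ge N$, let $L'$ be obtained from $L$ by suppressing jumps longer than $R$. Take the basic coupling of two copies of the $L'$ process. Give a discrepancy the weight $e^{-D/R}$, where $D$ is its distance from $N'\Z$. By (LIP), the total weight at time $u$, multiplied by $e^{-Cu}$, is a supermartingale. So a discrepancy at distance $D$ comes within $2R$ of $N'\Z$ before time $\tau_d$ with probability at most $Ce^{C\tau-D/R}$.

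The product of the $f_l$ is determined by the history within distance $2R$ of $N'\Z$. Hence $\Xi(L')$ changes by $o(1)$ when $N'$ is replaced by $N$. Moreover, if $F_u$ has twist $\lambda$ and $x\in((k-1)N',kN']$ is at distance $D$, then $E|T_xF_u-e^{\ii k\lambda}F_u|^2\le Ce^{C\tau-D/R}$. It follows that
\[
\sum_{x}\sum_{|y-x|>R}s(y-x)E|T_xF_u-T_yF_u|^2\le C\tau R^{1-\alpha}.
\]
By \eqref{duhamel}, \eqref{energy} and the Schwarz inequality, $|\Xi(L)-\Xi(L')|^2\le C\tau^2R^{1-\alpha}$. This tends to $0$ uniformly in $N'$.

Finally, for fixed $n$, $\Xi(L)$ tends to \eqref{charf} as $N'\uparrow\infty$. To see this, use the basic coupling and Gronwall's inequality with the summable weight $(1+|x|)^{-\alpha}$. Up to a constant, this weight dominates both its convolution with $p$ and the rate of a jump from $x$ across the origin.
\end{proof}

\subsection{Blocks with one entrance and one exit}\label{blocks}
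Let $K$ be a power of two with
\begin{equation}\label{K}
(\log n)^{1+\epsilon}\le K\le(\log n)^{1+2\epsilon}.
\end{equation}
For $\Phi$ on $\{1,\dots,K\}$, put $\cE_K(\Phi)=\sum_{1\le x<y\le K}(y-x)^{-1-\alpha}|\Phi_x-\Phi_y|^2$. Since $\alpha>1$, we have the fractional Morrey and Hardy inequalities
\begin{equation}\label{morrey}
\max_{x,y}|\Phi_x-\Phi_y|^2\le CK^{\alpha-1}\cE_K(\Phi),\qquad
\sum_{x=1}^Kx^{-\alpha}|\Phi_x-\Phi_1|^2\le C\cE_K(\Phi).
\end{equation}
Indeed, along nested dyadic intervals of lengths $2^r$, the standard deviations of $\Phi$ are $2^{r(\alpha-1)/2}\varsigma_r$ with $\sum_r\varsigma_r^2\le C\cE_K(\Phi)$. Both bounds follow by telescoping the averages.

Given a shift $a\in\{0,\dots,K-1\}$, let $a_j=a+jK$ and $B_j=(a_j,a_{j+1}]$. Let $\bar s(r)=K^2s(Kr)$ for $r\ne0$, and $\bar s(0)=1-\sum_{r\neq0}\bar s(r)=1-O(K^{1-\alpha})$. Define a zero-range generator $L^{\rm b}$ as follows. Jumps inside a block keep their rates. All other jumps are replaced by jumps from $a_j$ to $a_k+1$, with rate $\bar s(k-j)$.

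So a particle leaves $B_j$ only from its last site, and it then goes to the first site of $B_k$ with probability $P(j,k)=\bar s(k-j-1)$. The measure $\nu_\rho$ is still invariant. The ratio of $P(0,r)$ to $(1+|r|)^{-1-\alpha}$ lies between $cK^{1-\alpha}$ and $C$. Therefore, entry by entry,
\begin{equation}\label{P2}
P^2\le KP .
\end{equation}

\begin{lemma}\label{lem:blocks}
One can choose $K$ and $a$, depending on $n$, so that $\Xi(L^{\rm b})-\Xi(L)\to0$.
\end{lemma}

\begin{proof}
Let $\cE(\Phi)=\sum_{x\ne y}|x-y|^{-1-\alpha}|\Phi_x-\Phi_y|^2$. For both $L$ and $L^{\rm b}$ we have
\[
\sum_{x,y}Q(x,y)|\Phi_x-\Phi_y|^2\ge c\,\cE(\Phi).
\]
For $L^{\rm b}$, pairs in adjacent blocks are controlled by the Hardy inequality and the bond between the blocks. Pairs further apart are controlled by the Morrey inequality and the jumps from $a_j$ to $a_k+1$.

Apply \eqref{duhamel} with $\hat F_u$ built from $L^{\rm b}$ and $F_u$ built from $L$. Note that $F_u$ does not depend on $K$ or $a$. With $\hat\Phi_x=T_x\hat F_u$ and $\Phi_x=T_xF_u$, the integrand is $\theta/2$ times the expectation of
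\begin{multline*}
\sum_{j\ne k}\ \sum_{x\in B_j,\,y\in B_k}\Big\{s(x-y)(\hat\Phi_x-\hat\Phi_y)(\Phi_x-\Phi_y)\\
-s(a_j-a_k)(\hat\Phi_{a_j}-\hat\Phi_{a_k})(\Phi_{a_j+1}-\Phi_{a_k+1})\Big\}.
\end{multline*}
Fix a large number $A$. For $|j-k|\ge A$ the two rates have ratio $1+O(1/A)$, and the total rate out of $x$ is $O((AK)^{-\alpha})$. By the Morrey inequality, these terms sum to at most $CA^{-1/2}\cE(\hat\Phi)^{1/2}\cE(\Phi)^{1/2}$.

The terms with $|j-k|<A$ sum to at most $C\cE(\hat\Phi)^{1/2}\mathcal N^{1/2}$, where
\[
\mathcal N=\sum_{0<|j-k|<A}\Big\{\bar s(j-k)|\Phi_{a_j+1}-\Phi_{a_k+1}|^2+\sum_{x\in B_j,\,y\in B_k}s(x-y)|\Phi_x-\Phi_y|^2\Big\}.
\]
Two sites at distance $r$ lie in different blocks for at most a fraction $r/K$ of the shifts. So the average of $\mathcal N$ over $a$ is a translation invariant form, with Fourier multiplier at most
\[
C_A\min\{K^{2-\alpha}\xi^2,\ K^{-1}|\xi|^{\alpha-1}\}.
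\]
The sum of this over dyadic $K$ is at most $C_A|\xi|^\alpha$, and the multiplier of $\cE$ is of order $|\xi|^\alpha$. At least $c\log\log n$ values of $K$ satisfy \eqref{K}. By \eqref{energy}, some choice of $K$ and $a$ gives
\[
|\Xi(L^{\rm b})-\Xi(L)|\le CA^{-1/2}+C_A(\log\log n)^{-1/2}.
\]
Now let $A$ grow slowly with $n$.
\end{proof}

We fix this choice, and put $\bar N=N/K$. From now on $H_l$ is replaced on $B_j$ by the constant $H_{l,j}=H_l(a_j)$. This changes the exponent of $f_l$ by $O(K/n)$ in $L^2$. The $f_l$ are then functions of $W$ and the block masses $m_j$.

\subsection{Canonical measures}\label{canonical}
Let $\nu_{K,m}$ be $\nu_\rho$ on $\{1,\dots,K\}$, conditioned to have $m$ particles. Let $Z_K(m)$ be its partition function, and put
\[
G_K(m)=E_{\nu_{K,m}}[g(\eta(1))]=Z_K(m-1)/Z_K(m).
\]
Tilt to the density $z=m/K$ and apply the Edgeworth expansion in the local limit theorem \cite[Ch.~VII]{P}. Uniformly for $z$ near $\rho$, this gives
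\begin{equation}\label{edgeworth}
G_K(m)=\tilde g(z)+b_1(z)K^{-1}+b_2(z)K^{-2}+O(K^{-3}),
\end{equation}
with $b_1,b_2$ smooth. For a function $v$ of configurations with $m+1$ particles, let
\[
\Osc(v)=E_{\nu_{K,m}}\Big[\max_{x,y}|v(\eta+\delta_x)-v(\eta+\delta_y)|^2\Big].
\]

\begin{lemma}\label{lem:static}
Uniformly for $m/K$ near $\rho$:
\begin{itemize}
\item[(a)] $\Var_{\nu_{K,m+1}}(v)\le CK\Osc(v)$ for all $v$;
\item[(b)] there is a coupling $(\eta,\eta')$ of $\nu_{K,m}$ and $\nu_{K,m+1}$ such that, for all $v$, $E|v(\eta')-v(\eta+\delta_1)|^2\le C\Osc(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Adding a particle.} Let $\varrho=(m+1)/K$ and $\vartheta=\tilde g(\varrho)$. We use the discrete Stein kernel
\[
\chi(k)=\frac{\sum_{i>k}(i-\varrho)\nu_\varrho(i)}{\vartheta\,\nu_\varrho(k)}=\sum_{r\ge1}\frac{\vartheta^{r-1}(k+r-\varrho)}{g(k+1)\cdots g(k+r)} .
\]
It is positive and satisfies $g(k)\chi(k-1)=\vartheta\chi(k)+k-\varrho$ for $k\geq0$. The first term of the series and (LIP) show that $\chi\ge c$. The series converges geometrically, because $\vartheta<\liminf g$. Term by term we get $|\partial_\varrho\chi(k)|\le C(1+k)$ and, from (REG), $|\chi(k+1)-\chi(k)|\le C$.

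Sample $\eta$ from $\nu_{K,m}$, and add a particle at $x$ with probability $\chi(\eta(x))/S(\eta)$, where $S(\eta)=\sum_y\chi(\eta(y))\geq cK$. The result $\eta'$ has density
\[
\frac1{G_K(m+1)}\sum_x\frac{g(\eta'(x))\chi(\eta'(x)-1)}{S(\eta'-\delta_x)}=1+O(1/K)
\]
with respect to $\nu_{K,m+1}$. Here we used \eqref{edgeworth}, the fact that the numerators sum exactly to $\vartheta S(\eta')$, and $S(\eta'-\delta_x)=S(\eta')+O(1)$.

Let $\mathcal Bv(\eta)=E[v(\eta')|\eta]$. With norms and means taken in the canonical measures,
\begin{equation}\label{B1}
\big|\|\mathcal Bv\|^2-\|v\|^2\big|\le CK^{-1}\|v\|^2+\Osc(v),\qquad|E\mathcal Bv-Ev|\le CK^{-1}\|v\| .
\end{equation}
The laws of the chosen site at $\eta$ and at $\eta+\delta_y$ differ by $O(1/K)$ in total variation. Hence $(\mathcal Bv)(\eta+\delta_y)$ differs from $\mathcal B[v(\cdot+\delta_y)](\eta)$ by at most
\[
CK^{-1}\max_{x,x'}|v(\eta+\delta_y+\delta_x)-v(\eta+\delta_y+\delta_{x'})|.
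\]
Square this, sum over $y$, and change variables to $\eta+\delta_y$. Since $\sum_yg(\eta(y))\le CK$, the expectation is at most $CK^{-1}\Osc(v)$. Therefore
\begin{equation}\label{B2}
\Osc(\mathcal Bv)\le(1+CK^{-1/2})\Osc(v).
\end{equation}

\emph{Proof of (a).} Let $Ev=0$ and $\|v\|=1$. We may assume $\Osc(v)\le1/K$. Fix a large $A$ and put $R=\lceil A\sqrt K\rceil$. By \eqref{B1} and \eqref{B2}, for $r\le R$ the function $\mathcal B^rv$ has mean $o(1)$ and norm $1+o(1)$, and $\Osc(\mathcal B^rv)\le C_A\Osc(v)$.

Let $\tilde v=\sin(\pi r/R)\,\mathcal B^rv$ on configurations with $m+1-r$ particles, $0\le r\le R$, and let $\tilde v=0$ elsewhere. Under the product measure with mean mass $m+1-R/2$, we have $\Var(\tilde v)\ge1/2$ if $A$ is large. The one-site weights of this measure satisfy $\nu(k)\le Ce^{-c(k-i)}\nu(i)$ for $i\le k$. This gives a one-site Poincar\'e inequality, which tensorizes:
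\[
\tfrac12\le C\sum_{x=1}^KE|\tilde v(\eta+\delta_x)-\tilde v(\eta)|^2\le C_AK\Osc(v)+CA^{-2}.
\]
Taking $A$ large proves (a).

\emph{Proof of (b).} Multiply the joint law constructed above by $1-C/K$, and complete it to a coupling. The main part contributes at most $\Osc(v)$. The remainder has marginals at most $C/K$ times the canonical measures. For centered $v$, it contributes at most $CK^{-1}(\|v\|^2+\|\mathcal Bv\|^2+\Osc(v))$. Now use (a).
\end{proof}

\subsection{A Bochner inequality for the block masses}\label{lumped}
Let $\mathcal J$ be the set of integers within $\delta K$ of $\rho K$, for a small fixed $\delta>0$. By \eqref{edgeworth}, $G_K$ is increasing on $\mathcal J$, and its second difference there has the sign of $\tilde g''(\rho)$. Extend it affinely on each side of $\mathcal J$ to a function $G$ on $\{m_0,m_0+1,\dots\}$, with
\begin{equation}\label{G}
G(m_0)=0,\qquad c/K\le G'\le C/K,\qquad \tilde g''(\rho)\,G''\ge0 .
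\end{equation}
Here $G'(m)=G(m+1)-G(m)$, and the integer $m_0$ may be negative.

Let $\bar\nu$ be the probability with $G(m)\bar\nu(m)=\theta\bar\nu(m-1)$. On $\mathcal J$ it is proportional to the law of a block mass. Both laws give the complement of $\mathcal J$ probability $O(e^{-cK})$. By \eqref{K}, this is smaller than any power of $n$.

Put $\Omega=P-I$ and $\gamma_0=K^{-3}$. For $\gamma\ge-\gamma_0$, define
\[
\mathcal R_\gamma=(I-\gamma\Omega)^{-1},\qquad\Omega_\gamma=\mathcal R_\gamma\Omega .
\]
The off-diagonal entries of $\Omega_\gamma$ are nonnegative. For $\gamma>0$ this holds because $\mathcal R_\gamma$ is stochastic and $\Omega_\gamma=(\mathcal R_\gamma-I)/\gamma$. For $|\gamma|\le\gamma_0$ it follows from the Neumann series and \eqref{P2}. The mean displacement of $\Omega_\gamma$ is $1$, and
\begin{equation}\label{resolvent}
\Omega_\gamma-\Omega_{\gamma'}=(\gamma-\gamma')\Omega_\gamma\Omega_{\gamma'} .
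\end{equation}
The parameter $\gamma$ acts as an added viscosity.

Let $\bar L_\gamma$ be the zero-range generator on the ring of $\bar N$ sites, with rate $G$ and jump matrix $\Omega_\gamma$. The product of the $\bar\nu$ is invariant. We have
\[
\bar L_\gamma F=\sum_jG(m_j)T_j^{-1}\mu^\gamma_j(F),\qquad\text{where}\quad\mu^\gamma_j(F)=\sum_{k\in\Z}\Omega_\gamma(j,k)T_kF
\]
is the response of $F$ to a jump out of $j$. Hats denote the same objects for the adjoint, whose jump matrix is the transpose $\Omega_\gamma^{\sf T}$.

Call a linear statistic $U=\<\phi\>$ \emph{admissible} if $\pi=\Omega\phi$ satisfies $\pi\ge0$ and $P\pi\le2\pi$. Every periodic $\pi$ with these properties comes from a profile $\phi$, with $c_\phi=\sum_j\pi_j$. For such $U$ we have $\mu^\gamma(U)=\mathcal R_\gamma\pi\ge0$, and $\|\mathcal R_\gamma\pi\|\le2\|\pi\|$ in $\ell^2$ of a period. Admissible $\hat U$ and $\hat\pi$ are defined with $P^{\sf T}$ in place of $P$.

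\begin{proposition}\label{bochner}
Let $U,\hat U$ be admissible, $\gamma\ge-\gamma_0$ and $u,u'\ge0$. Then the responses $\mu=\mu^\gamma(e^{u\bar L_\gamma}U)$ and $\hat\mu=\hat\mu^\gamma(e^{u'\bar L_\gamma^*}\hat U)$ are nonnegative, and
\[
\sum_jE[\hat\mu_j\,\mu_j]\le C\|\hat\pi\|\,\|\pi\|,
\]
with $C$ independent of $\gamma$, $u$ and $u'$.
\end{proposition}

\begin{proof}
Write $\bar L=\bar L_\gamma$ and $D_i=T_i-1$. For any $F$ we have $T_i\bar LF=\bar LT_iF+G'(m_i)\mu^\gamma_i(F)$. So along the semigroup,
\begin{equation}\label{tangent}
\partial_u\mu_i=\bar L\mu_i+\sum_{k\in\Z}\Omega_\gamma(i,k)G'(m_k)\mu_k .
\end{equation}
This system preserves positivity.

Now let $F=e^{u\bar L}U$. The sum $\sum_j\mu_j$ is the constant $c_\phi$, so $\mu$ and the $D_iF$ are bounded. The symmetric matrix $X_{ij}=D_iD_jF$, indexed by the ring, vanishes at $u=0$. With $G'=\operatorname{diag}(G'(m_j))$, it solves
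\[
\partial_uX=\bar LX+G'\Omega_\gamma X+X\Omega_\gamma^{\sf T}G'+\operatorname{diag}\big(G''(m_j)T_j\mu_j\big).
\]
The first term generates averages, and the next two generate congruences. The last has the sign of $\tilde g''(\rho)$. By the Trotter formula, $\tilde g''(\rho)X$ is positive semidefinite. The same holds for the matrix $\hat X$ of $\hat F=e^{u'\bar L^*}\hat U$.

Since $G(m_j)T_j^{-1}=\theta T_j^*$, we can write
\[
\bar L^*\hat F=\theta\sum_iD_i^*\hat\mu_i+\text{constant},\qquad\bar LD_iF=\theta\sum_jD_j^*(\Omega_\gamma X)_{ji}.
\]
Also $D_j\hat\mu_i=(\Omega_\gamma^{\sf T}\hat X)_{ij}$. Therefore
\begin{equation}\label{identity}
\begin{split}
\Cov(\bar L^*\hat F,\bar LF)&=\theta\sum_iE[\hat\mu_i\,D_i\bar LF]\\
&=\theta\sum_iE[G'(m_i)\hat\mu_i\mu_i]+\theta^2E\operatorname{tr}\big(\Omega_\gamma^{\sf T}\hat X\Omega_\gamma X\big).
\end{split}
\end{equation}
The trace is nonnegative, because $\Omega_\gamma^{\sf T}\hat X\Omega_\gamma$ and $X$ are semidefinite with the same sign. On the other hand $\bar LF=e^{u\bar L}\bar LU$, so
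\[
\Var(\bar LF)\le\Var(\bar LU)=\Var(G)\|\mathcal R_\gamma\pi\|^2,\qquad\Var(G)=\theta E[G']\le C/K .
\]
The same bound holds for $\hat F$. Since $G'\ge c/K$, the result follows.
\end{proof}

We attach an admissible statistic to each observable. Let
\[
\Delta^l_j=\sum_{k\in\Z}P(j,k)|H_{l,k}-H_{l,j}|,\qquad\pi^l=\sum_{r\ge0}2^{-r}P^r\Delta^l .
\]
Then $\pi^l\geq\Delta^l$ and $P\pi^l\le2\pi^l$. Let $U_l$ be the corresponding statistic, and define $\hat\pi^l$ and $\hat U_l$ with $P^{\sf T}$. The first moment of $P$ is bounded, so
\begin{equation}\label{pinorm}
\|\pi^l\|+\|\hat\pi^l\|\le C(K/n)^{1/2}.
\end{equation}

\begin{corollary}\label{viscosity}
For $\gamma\ge0$, the function $F_u$ built from $\bar L_\gamma$ satisfies
\begin{equation}\label{dom}
|\mu^\gamma(F_u)|\le n^{-1/2}\sum_{\tau_l>u}\mu^\gamma\big(e^{(\tau_l-u)\bar L_\gamma}U_l\big).
\end{equation}
For $\gamma,\gamma'\ge0$ we have $|\Xi(\bar L_\gamma)-\Xi(\bar L_{\gamma'})|\le C|\gamma-\gamma'|Kn^{-1/2}$.
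\end{corollary}

\begin{proof}
By \eqref{tangent}, the bound \eqref{dom} propagates between the times $\tau_l$. If $|F|\le1$, multiplication by $f_l$ increases $|\mu_i^\gamma(F)|$ by at most $n^{-1/2}(\Omega_\gamma\psi)(i)$, where $\psi(k)=|H_{l,k}-H_{l,i}|$. Since $\Omega\psi\le\Delta^l$, we have $\Omega_\gamma\psi\le\mathcal R_\gamma\pi^l$. This proves \eqref{dom}, and the adjoint bound is the same.

By \eqref{duhamel} and \eqref{resolvent},
\[
\partial_\gamma\Xi(\bar L_\gamma)=\theta\int_0^{\tau_d}\sum_jE\big[\hat\mu^\gamma_j(\hat F_u)\,\mu^\gamma_j(F_u)\big]\,du .
\]
By \eqref{dom}, Proposition \ref{bochner} and \eqref{pinorm}, its modulus is at most $Cn^{3/2}\cdot n^{-1}\cdot K/n$.
\end{proof}

\subsection{The interpolation}\label{interp}
We enlarge the state of a block. Let $\omega=(\omega^m)_{m\in\mathcal J}$ be the Markov chain whose consecutive terms are coupled as in Lemma \ref{lem:static}(b). It takes finitely many values, and $\omega^m$ has law $\nu_{K,m}$. A block now has state $(m,\omega)$, where $m$ has law $\bar\nu$ and is independent of $\omega$. We call $m$ its level.

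Let $\Pi$ be the expectation over $\omega$. For a function $v$ on a level $m\in\mathcal J$, let $\check v(\eta)=E[v|\omega^m=\eta]$. Put
\begin{gather*}
\kappa=K^{-1+\epsilon},\qquad M=K^{\alpha-1+2\epsilon},\\
q_m=\big(1-\kappa/G(m)\big)_+^{1/2},\qquad \mathcal Q_m=q_mI+(1-q_m)\Pi .
\end{gather*}
Level $m$ is \emph{active} if $m-1,m\in\mathcal J$.

Let $A^{\rm b}$ be the generator of the jumps inside a block, with killing at the exit rate $g(\eta(K))$. Let $S^{\rm b}$ be the generator of the jumps inside a block with the symmetrized rates $(p(x)+p(-x))/2$. On active levels put $\mathcal Sv=S^{\rm b}\check v-K^2(v-\check v)$, where $\check v$ and $S^{\rm b}\check v$ are evaluated at $\omega^m$. This is a reversible Markov generator. On other levels put $\mathcal S=0$.

We describe a block by three operators: $T$ adds a particle at the entrance, $\hat T$ adds one at the exit, and $A$ acts within a level. Let $v$ be a function on level $m$, so that $Tv$ and $\hat Tv$ are functions on level $m-1$. The idealized block is
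\[
T^0v=\hat T^0v=\mathcal Q_mv,\qquad A^0v=-G(m)v+\kappa(\Pi v-v)+M\mathcal Sv .
\]
On active levels the true block is
\[
T^1v=\check v(\omega^{m-1}+\delta_1),\qquad\hat T^1v=\check v(\omega^{m-1}+\delta_K),\qquad A^1v=A^{\rm b}\check v-K^2(v-\check v).
\]
On other levels we let it coincide with the idealized block.

For $w\in\mathbb C$ let $T^w=(1-w)T^0+wT^1$, and define $\hat T^w$ and $A^w$ likewise. Let $O^w=\theta(\hat T^{\bar w})^*$. This is the kernel of the exit rates, and it is affine in $w$. On level $m$, its total mass is $G(m)$ for $w=0$. On active levels it is $g(\omega^m(K))$ for $w=1$. With subscripts indicating the block, and $W$ updated as before, define
\[
L_w=\sum_jA_j^w+\sum_{j,k}P(j,k)\,O^w_jT^w_k .
\]

For $w\in[0,1]$ we have $T^w1=\hat T^w1=1$, $A^w1=-O^w1$ and $(A^w)^*1=-\theta(T^w)^*1$. So $L_w$ is a Markov generator and the product measure is invariant. The adjoint has the same form, with the blocks reflected and $P$ transposed.

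Under $L_1$, the configurations $\omega_j^{m_j}$ evolve by $L^{\rm b}$ until some mass reaches an endpoint of $\mathcal J$. By stationarity, this happens before time $\tau_d$ with probability at most $CNn^{3/2}e^{-cK}$. Hence
\begin{equation}\label{L1}
\Xi(L_1)-\Xi(L^{\rm b})\to0 .
\end{equation}

\begin{proposition}\label{sector}
Let $\zeta=1-w+1/(2M)$. On the domain
\[
\mathcal D=\Big\{w:\ 0<|\zeta|<2,\ |\arg\zeta|<\frac\pi{2(1+\epsilon)}\Big\},
\]
the function $w\mapsto\Xi(L_w)$ is holomorphic and bounded by $1$.
\end{proposition}

\begin{proof}
Each sector contributes an entire function of $w$. So it suffices to show that $\Re\<F,L_wF\>\le0$ for twisted $F$, where the inner product is linear in its second argument. Since $P$ is doubly stochastic, the Schwarz inequality reduces this to a statement about one block:
\[
\fd_w(v):=-\Re\<v,A^wv\>-\tfrac\theta2\|T^wv\|^2-\tfrac\theta2\|\hat T^{\bar w}v\|^2\ge0 .
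\]
The form $\fd_w$ is a sum over levels, and $\fd_w=\fd_0\ge0$ on inactive levels.

Let $v$ live on an active level $m$. Put $\Phi_x=\check v(\omega^{m-1}+\delta_x)$ for $1\le x\le K$, and $\Phi_0=\Phi_{K+1}=T^0v$. As in \eqref{energy},
\[
\fd_1=-\<v,\mathcal Sv\>\asymp\bar\nu(m)E\big[\cE_K(\Phi)+K^2|v-\check v|^2\big],\qquad\fd_0=M\fd_1+2\kappa\|v-\Pi v\|^2 ,
\]
and $\Im\<v,A^1v\>=\theta\Im\sum_{x=1}^{K-1}\<\Phi_x,\Phi_{x+1}\>$. Expanding the squares gives
\begin{align*}
\fd_w={}&(1-\Re w)\fd_0+(\Re w)\fd_1+\tfrac\theta2\big(\Re w-|w|^2\big)\big(\|\Phi_1-\Phi_0\|^2+\|\Phi_K-\Phi_0\|^2\big)\\
&+\theta(\Im w)\Im\sum_{x=0}^K\<\Phi_x,\Phi_{x+1}\> .
\end{align*}
By Lemma \ref{lem:static} and \eqref{morrey},
\[
\|v-\Pi v\|^2\le CK^\alpha\fd_1,\qquad\|\Phi_1-\Phi_0\|^2+\|\Phi_K-\Phi_0\|^2\le CK^{\alpha-1}\fd_1 .
\]

The last sum in $\fd_w$ runs over a closed cycle. Its imaginary part is therefore unchanged when a common function is subtracted from all the $\Phi_x$. In particular, dropping $\Phi_0$ from the cycle changes it by at most $CK^{\alpha-1}\fd_1$. On the remaining cycle of length $K$, with cyclic distance $\operatorname{dist}$, Plancherel's identity gives
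\[
\Big|\Im\sum_x\bar\Phi_x\Phi_{x+1}\Big|\le C\sum_{x\ne y}\frac{|\Phi_x-\Phi_y|^2}{\operatorname{dist}(x,y)^2}\le C(\log K)K^{\alpha-1}\cE_K(\Phi).
\]
In the second step we used the Morrey inequality for the pairs with $\operatorname{dist}(x,y)<|x-y|$.

Since $|\Re w-|w|^2|\le|w||1-w|$, we conclude that for $w\in\mathcal D$,
\[
\fd_w\ge\big\{1+(M-1)\Re(1-w)-CK^{-\epsilon}M|1-w|\big\}\fd_1 .
\]
On $\mathcal D$ we have $\Re\zeta\ge c|\zeta|$, so the bracket is positive for large $n$.
\end{proof}

\subsection{An invariant cone}\label{cone}
In this subsection $0\le w\le K^{-20}$, and we often omit the superscript $w$. Let $F$ be real, and equal to a multiple of $W$ plus a function bounded on each sector. Put $\mu_i=\mu_i(F)=\sum_{k\in\Z}\Omega(i,k)T_kF$. Let $F^i$ be $F$ evaluated with one more particle at $i$ and all the $\omega_j$ unchanged. Consider the linear functionals
\begin{align*}
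\ell_1(F)&=K^2\mu_i-(P\mu)_i,\\
\ell_2(F)&=2\mu_i|_{\omega_j=\omega}-\mu_i|_{\omega_j=\omega'},\\
\ell_3(F)&=K^{-10}\mu_i-\big(F^i|_{\omega_i=\omega}-F^i|_{\omega_i=\omega'}\big).
\end{align*}
Let $\cK$ be the cone of those $F$ for which they are nonnegative at every state, for all $i,j,\omega,\omega'$. On $\cK$ we have $\mu\ge0$, by taking $\omega=\omega'$ in $\ell_2$. Admissible statistics belong to $\cK$.

\begin{proposition}\label{invariant}
The semigroup $e^{uL_w}$ preserves $\cK$. The adjoint semigroup preserves the cone defined with $\hat T$ and $P^{\sf T}$.
\end{proposition}

\begin{proof}
The two statements have the same proof. On a sector $L_w$ is bounded. So it suffices to show, for $F\in\cK$ and each functional $\ell$, that $\ell(L_wF)\ge-C_*\ell(F)$, where $C_*$ may depend on $n$ and the sector. Then $I+hL_w$ preserves $\cK$ for small $h$. Call a term \emph{harmless} if it is at least $-C_*\ell(F)$.

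\emph{The equation for $\mu$.} Write $L_wF=\sum_j(\mathcal C_jF+O_j\mu_j)$, where $\mathcal C=A+OT$. This is a Markov generator that changes only $\omega$, with total rate at most $K^3$. We get
\[
\mu_i(L_wF)=L_w\mu_i+(PR)_i-R_i,\qquad R_i=[T,O]_i\,\mu_i+[T,\mathcal C]_i\,F .
\]
On level $m$, the commutator $\Gamma=[T^0,O^0]$ equals $G(m+1)\mathcal Q_{m+1}^2-G(m)\mathcal Q_m^2$. Our choice of $q_m$ gives
\[
G(m)\mathcal Q_m^2=(G(m)-\kappa)_+I+\min\{G(m),\kappa\}\Pi .
\]
So $\Gamma$ is a nonnegative kernel with row sums $G'(m)$. The kernel $[T,O]-\Gamma$ has norm $O(wK)$. Also $|[T,\mathcal C]_iF|\le CK^{-7}\mu_i$, because $\ell_3\ge0$. Using $\ell_2\ge0$, we obtain
\begin{equation}\label{R}
R_i=\Gamma_i\mu_i+O(K^{-7})\mu_i,\qquad cK^{-1}\mu_i\le R_i\le CK^{-1}\mu_i .
\end{equation}

\emph{The functional $\ell_1$.} The term $L_w\ell_1(F)$ is harmless. By \eqref{R}, the other terms are at least $K^{-1}\{cK^2P\mu-CK^2\mu-CP^2\mu\}_i$. This is harmless by \eqref{P2} and the identity $K^2\mu=\ell_1+P\mu$.

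\emph{The functional $\ell_2$.} Sort the transitions of $L_w$ by their effect on everything except $\omega_j$. After a transition of a given type, $\mu_i$ takes values in some interval $[y,2y]$ as $\omega_j$ varies. If the type has the same rate from $\omega$ and from $\omega'$, its contribution is therefore harmless. After adding trivial moves inside block $j$, this covers all transitions except exits from $j$.

The exit rates from $j$ toward $k$ differ only on active levels, and there by $O(wK)P(j,k)$. On these levels the two rates have a common part, at least $\kappa P(j,k)/3$, which resamples $\omega_j$. This part gains at least $\kappa yP(j,k)/3$, which pays for the difference of rates in the gain terms. The difference in the loss terms is $O(wK)\mu_i$.

Next, $\Gamma_k\mu_k$ also varies by at most a factor $2$ with $\omega_j$. So by \eqref{R} and $\ell_1\ge0$, the terms $PR-R$ contribute at least $-C\mu_i/K$. Finally, the part $(1-w)\kappa(\Pi-I)$ of $A_j$ contributes a harmless term plus at least $\kappa\mu_i/4$. Since $\kappa K\to\infty$, this pays for all the remaining errors.

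\emph{The functional $\ell_3$.} Transitions other than exits from $i$ are harmless as before. The resampling part of $A_i$ gives a surplus of at least $K^{-10}\kappa\mu_i/4$. The terms $PR-R$ cost at most $CK^{-11}\mu_i$.

It remains to treat exits from $i$. Let $m=m_i$, and let $r=G(m)+O(wK)$ be the current exit rate. In $(L_wF)^i$ the exits take place from level $m+1$. Their part $w(O^1-O^0)$ contributes
\[
w\big\{(O^1-O^0)_i(\mu_i+T_iF)-F\cdot(O^1-O^0)_i1\big\}=O(wK)\mu_i ,
\]
which the surplus absorbs.

Their part $O^0$ remembers $\omega_i$ only at rate $q_{m+1}G(m+1)$. If this rate is positive, then $m>m_0$ and
\[
q_{m+1}G(m+1)\le G(m+1)-\kappa/2\le r .
\]
Apply $\ell_3\ge0$ at the state reached after the exit. It shows that the gain term of $K^{-10}\mu_i$ dominates the difference of the two gain terms of $F^i$. The loss terms add up to $-G(m+1)\ell_3+K^{-10}(G(m+1)-r)\mu_i$. This is harmless, since $r\le G(m+1)$.
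\end{proof}

\begin{proposition}\label{smallw}
For $0\le w\le K^{-20}$, we have $|\Xi(L_w)-\Xi(\bar L_{\gamma_0})|\le CKn^{-1/2}$.
\end{proposition}

\begin{proof}
Let $F$ be a twisted function of the masses and $W$, and let $\hat F$ be any function with the opposite twist. Then $L_wF=\sum_jO^w_j\mu^0_j(F)$ and $\bar L_\gamma F=\sum_jO^0_j\mu_j^\gamma(F)$. By \eqref{resolvent},
\begin{equation}\label{cross}
E[\hat F(L_w-\bar L_\gamma)F]=\theta\sum_jE\Big[\big\{-\gamma\hat\mu_j(\hat F)+w(\hat T^1_j-\hat T^0_j)\hat F\big\}\,\mu^\gamma_j(F)\Big].
\end{equation}
Here $\hat\mu_j(\hat F)=\sum_{k\in\Z}\Omega^{\sf T}(j,k)\hat T^w_k\hat F$.

\emph{Linear statistics.} For admissible $U,\hat U$ and $\tau>0$, let
\[
I_\gamma=\theta\int_0^\tau\sum_jE\Big[\hat\mu_j\big(e^{uL_w^*}\hat U\big)\,\mu_j^\gamma\big(e^{(\tau-u)\bar L_\gamma}U\big)\Big]du .
\]
Both factors are nonnegative, by Propositions \ref{bochner} and \ref{invariant}. We claim that
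\begin{equation}\label{claim}
I_{\gamma_0}\le C\tau\|\hat\pi\|\,\|\pi\| .
\end{equation}
By homogeneity we may assume $\sum_j\pi_j=\sum_j\hat\pi_j$. Then $e^{\ii\lambda U}$ and $e^{\ii\lambda\hat U}$ have opposite twists. In each sector put
\[
\Lambda(L,L')=-\lim_{\lambda\to0}\lambda^{-2}E\big[e^{\ii\lambda\hat U}(e^{\tau L}-e^{\tau L'})e^{\ii\lambda U}\big].
\]
We compute this by Duhamel's formula and \eqref{cross}. Each of the two factors there vanishes at $\lambda=0$. Each is differentiable in $\lambda$, since the jumps have a first moment. In the adjoint cone, $|(\hat T_j^1-\hat T_j^0)\hat F|\le\hat\mu_j(\hat F)$. Hence $\Lambda(L_w,\bar L_\gamma)=-(\gamma+O(w))I_\gamma$ in each sector. Since $w$ is much smaller than $\gamma_0$,
\[
\Lambda(\bar L_{\gamma_0},\bar L_{-\gamma_0})=\Lambda(L_w,\bar L_{-\gamma_0})-\Lambda(L_w,\bar L_{\gamma_0})\ge\tfrac12\gamma_0\big(I_{-\gamma_0}+I_{\gamma_0}\big).
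\]
Differentiate in $\gamma$ as in Corollary \ref{viscosity}. This writes the left side as $\theta$ times the integral, over $|\gamma|\le\gamma_0$ and $0\le u\le\tau$, of the pairing in Proposition \ref{bochner}. After summing over sectors, it is at most $C\gamma_0\tau\|\hat\pi\|\|\pi\|$. This proves \eqref{claim}.

\emph{The observables $f_l$.} Write $\hat F\prec\hat V$ if $|\ell(\hat F)|\le\ell(\hat V)$ for all functionals $\ell$ of the adjoint cone. Equivalently, $\hat V+\Re(z\hat F)$ is in that cone whenever $|z|=1$. So the adjoint semigroup preserves this relation.

Let $|\hat F|\le1$, let $\ell$ be a functional with index $i$, and let $z=T_if_l$ at the state in question. We have
\[
|\hat\mu_k(f_l\hat F)-z\hat\mu_k(\hat F)|\le n^{-1/2}\big(\hat\Delta^l_k+2|H_{l,k}-H_{l,i}|\big).
\]
At $\hat U_l$, the three functionals are at least $(K^2-2)\hat\pi_i^l$, $\hat\pi_i^l$ and $K^{-10}\hat\pi_i^l$. It follows that $|\ell(f_l\hat F)-z\ell(\hat F)|\le3n^{-1/2}\ell(\hat U_l)$. By induction on $l$,
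\[
\hat F_u\prec3n^{-1/2}\sum_{\tau_l<u}e^{(u-\tau_l)L_w^*}\hat U_l .
\]
This controls both terms in the braces of \eqref{cross}. Insert it, together with \eqref{dom}, into \eqref{duhamel} with $\gamma=\gamma_0$. Then apply \eqref{claim} to each pair $\hat U_l,U_{l'}$ with $l<l'$ and $\tau=\tau_{l'}-\tau_l$. By \eqref{pinorm}, the total is at most $Cn^{-1}\cdot n^{3/2}\cdot K/n$.
\end{proof}

\subsection{Analytic continuation}\label{continuation}

\begin{proposition}\label{w1}
As $n\uparrow\infty$, $\Xi(L_1)-\Xi(\bar L_{\gamma_0})\to0$.
\end{proposition}

\begin{proof}
The function $\Psi(w)=\frac12\{\Xi(L_w)-\Xi(\bar L_{\gamma_0})\}$ is holomorphic on $\mathcal D$ and bounded by $1$. On the segment $\mathcal I=[0,K^{-20}]$ its modulus is at most $n^{-1/3}$. By the two-constants theorem \cite[Ch.~4]{R}, we have $|\Psi(1)|\le n^{-\varpi/3}$, where $\varpi$ is the harmonic measure of $\mathcal I$ in $\mathcal D\setminus\mathcal I$, seen from $1$.

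The map $w\mapsto\zeta^{1+\epsilon}$ sends $\mathcal D$ to a fixed half disc, and sends $1$ to $(2M)^{-1-\epsilon}$. Consider the Green potential in $\mathcal D$ of the uniform probability on $\mathcal I$. It is at most $C\log K$ everywhere, and at least $cM^{-1-\epsilon}$ at $w=1$. By the maximum principle,
\[
\varpi\ge\frac c{M^{1+\epsilon}\log K}.
\]
By \eqref{eps} and \eqref{K}, $\varpi\log n\to\infty$.
\end{proof}

\subsection{Identification}\label{identification}
For $b>0$, consider the KPZ equation
\begin{equation}\label{kpz}
\partial_th=b\tilde g'(\rho)\Delta h+\tfrac12\tilde g''(\rho)(\nabla h)^2+\sqrt{2b\theta}\,\dot{\mathcal W},
\end{equation}
started from a Brownian motion with $E[h_0(x)^2]=\sigma^2|x|$. We use two published results.

The first concerns \emph{energy solutions}. These are continuous processes for which $\nabla h_t$ is a white noise of variance $\sigma^2$ at each time, and for which the martingale formulation of \eqref{kpz} holds. The nonlinear term is defined as the limit of time integrals of the centered, mollified square, and it must have zero quadratic variation. The time reversal must satisfy the same conditions with the opposite nonlinearity. By \cite[Theorems 2.4 and 2.10]{GP}, the energy solution is unique in law. It is the Cole-Hopf solution plus a deterministic drift, which is $t/24$ in standard units.

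The second is \cite[Theorem 1.8]{Wu}. With this drift added, the Cole-Hopf solution converges under $1:2:3$ scaling to the KPZ fixed point, locally uniformly in $t>0$ and $x$. This holds for each continuous rescaled initial profile bounded above by $C(1+|x|)$. Letting $b\downarrow0$ in \eqref{kpz} is this scaling limit. So, conditioning on $h_0$, the energy solution converges as $b\downarrow0$ to the limit in Theorem \ref{main}.

\begin{proposition}\label{weak}
Fix $b>0$ and let $\gamma=bn^{1/2}/K$. Then $\Xi(\bar L_\gamma)$ converges to the value of \eqref{charf} for the energy solution of \eqref{kpz}.
\end{proposition}

\begin{proof}
We follow the scheme of \cite{GJS,S}. The rates now depend on $n$, so we give the estimates. Constants in this proof may depend on $b$.

\emph{The stochastic differential.} The symbol $\psi$ of $-\Omega$ satisfies $\Re\psi\ge0$, $|\psi(\xi)|\asymp|\xi|$ on $[-\pi,\pi]$, and
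\[
\psi(\xi)=-\ii\xi+O(\xi^2+K^{1-\alpha}|\xi|^\alpha).
\]
The symbol of $-\Omega_\gamma$ is $\psi_\gamma=\psi/(1+\gamma\psi)$. Since $\alpha>3/2$,
\begin{equation}\label{symbol}
\begin{gathered}
n^{3/2}K^{-1}\psi_\gamma(Kk/n)=-\ii n^{1/2}k+bk^2+o(1)\big(|k|^\alpha+|k|^3\big),\\
\Re\psi_\gamma(\xi)\ge c\min\{\gamma\xi^2,\gamma^{-1}\}.
\end{gathered}
\end{equation}
For $\varphi\in C_c^\infty(\R)$, let $H^t$ be the profile built from $\varphi$ at time $tn^{3/2}$, as $H_l$ was built from $\varphi_l$. Let $\varphi^t_j=\varphi((a_j-\tilde g'(\rho)tn^{3/2})/n)$. Let $\bar h_t(\varphi)$ be $n^{-1/2}\<H^t\>$ at time $tn^{3/2}$, centered, and with the initial height at the origin subtracted. At fixed times the gradient of $\bar h_t$ converges to white noise, by the central limit theorem. Put
\[
V(m_j)=G(m_j)-\theta-\tilde g'(\rho)(m_j-Em_j)/K ,
\]
which has mean zero and $L^2$ norm $O(1/K)$. Dynkin's formula and \eqref{symbol} give
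\begin{multline*}
\bar h_t(\varphi)-\bar h_0(\varphi)=b\tilde g'(\rho)\int_0^t\bar h_u(\varphi'')\,du\\
+\int_0^tK\sum_j\varphi^u_jV(m_j)\,du+\mathcal M_t(\varphi)+o(1).
\end{multline*}
The error is uniform on bounded time intervals, in $L^1$. We have included in it the jumps longer than $\bar N/4$. The martingale $\mathcal M(\varphi)$ then has jumps of size $O(n^{-1/2})$. Its bracket tends to $2b\theta t\|\varphi\|_{L^2}^2$, by Plancherel's identity, \eqref{symbol} and $\Var(G)\to0$.

\emph{The Boltzmann-Gibbs principle.} Let $V_{\ell,j}$ be the conditional expectation of $V(m_j)$ given $z_{\ell,j}=(m_j+\dots+m_{j+\ell-1})/(K\ell)$. Apply \eqref{edgeworth} with $K\ell$ in place of $K$. The modification of $G$ outside $\mathcal J$ is negligible. For $\ell\le n$ we get, in $L^2$,
\begin{equation}\label{ensembles}
V_{\ell,j}=\tfrac12\tilde g''(\rho)\Big\{(z_{\ell,j}-\rho)^2-\frac{\sigma^2}{K\ell}\Big\}+O\big((K\ell)^{-3/2}\big).
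\end{equation}

The zero-range process with rate $G$ on a complete graph has spectral gap at least $\inf G'\ge c/K$. This is in \cite{BCDP}, and it also follows from \eqref{identity} with $\hat F=F$. Let $\Var_j$ be the variance given the total mass of the $2\ell$ sites starting at $j$, and all other masses. The gap and \eqref{symbol} give
\begin{align*}
\sum_jE\Var_j(F)&\le CK\sum_{1\le r\le2\ell}\sum_jE|T_{j+r}F-T_jF|^2\\
&\le CK\ell\,(\gamma+\ell^2/\gamma)\,\<F,-\bar L_\gamma F\> .
\end{align*}
The function $V_{\ell,j}-V_{2\ell,j}$ is centered under this conditioning, and has norm at most $C/(K\ell)$. The $H_{-1}$ bound for additive functionals \cite[Lemma 4.3]{CLO} therefore yields
\[
E\sup_{t'\le t}\Big|\int_0^{t'}K\sum_j\varphi_j^u(V_{\ell,j}-V_{2\ell,j})\,du\Big|^2\le Ctn^{-1/2}\Big(\frac\gamma\ell+\frac\ell\gamma\Big).
\]
Sum over dyadic $\ell$ by Minkowski's inequality. The scales $\ell\le\gamma$ contribute $O(t/K)$, which vanishes. The scales $\gamma\le\ell\le\varepsilon n/K$ contribute $O(t\varepsilon)$.

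At $\ell\asymp\varepsilon n/K$, independence shows that the time integral of $K\sum_j\varphi_j^uV_{\ell,j}$ has second moment $O(t^2/\varepsilon)$. The remainder in \eqref{ensembles} contributes $O(t^2/(\varepsilon^2n))$. Now choose $\varepsilon=\max\{\sqrt t,\gamma K/n\}$. This shows that, apart from the vanishing part, the increments of the nonlinear term over a time $t$ have second moment at most $Ct^{3/2}$.

\emph{Limit points.} By the Kolmogorov-Centsov criterion and the martingale central limit theorem, all terms are tight and have continuous limits. In any limit point the nonlinear term has zero quadratic variation. It is within $O(\sqrt{t\varepsilon})$ in $L^2$ of the time integral of the centered square, mollified at scale $\varepsilon$. The reversed process has jump matrix $\Omega_\gamma^{\sf T}$ and obeys the same estimates. So every limit point is an energy solution, and uniqueness gives the result.
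\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
By Lemmas \ref{lem:ring} and \ref{lem:blocks}, \eqref{L1} and Proposition \ref{w1}, the expectation \eqref{charf} equals $\Xi(\bar L_{\gamma_0})+o(1)$. By Corollary \ref{viscosity}, this is within $Cb$ of $\Xi(\bar L_\gamma)$ for $\gamma=bn^{1/2}/K$, and $C$ does not depend on $b$. Let $n\uparrow\infty$ using Proposition \ref{weak}, and then let $b\downarrow0$. \qed

\end{document}
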